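\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathbb B}
\newcommand{\one}{\mathbf 1}
\newcommand{\CC}{\mathcal C}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\Pk}{\mathcal P}
\newcommand{\RR}{\mathcal R}
\newcommand{\VV}{\mathcal V}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\he}{\hat{\mathrm e}}
\newcommand{\Ceff}{C^{\mathrm{eff}}_L}
\newcommand{\Cbd}{C^{\mathrm{bd}}_L}
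\newcommand{\Cbk}{C^{\mathrm{bulk}}_L}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\title[A CLT for effective conductance without ellipticity]
{A central limit theorem for the effective conductance: Degenerate laws, sharp tail condition and Berry--Esseen rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the effective conductance of a box of side $L$ in $\Z^d$, $d\ge2$, with linear boundary data and i.i.d.\ conductances. Biskup, Salvi and Wolff proved a central limit theorem for conductances that are uniformly close to a constant. We allow any non-constant law on $[0,\infty)$ for which the positive conductances are supercritical, Bernoulli percolation included. We prove that the fluctuations are asymptotically Gaussian on the scale $L^{d/2}$ if and only if $\PP(a>s)=o(s^{-\alpha_d})$, where $\alpha_d=\max\{\frac{2(d-1)}{3d},\frac{d-2}d\}$. If the conductances have a moment of order greater than two, we bound the Kolmogorov distance to the normal law by a multiple of $L^{-d/2}$, with no logarithmic factor. The main tool is a Meyers estimate that holds up to the boundary, for all exponents $p\ge2$, and under no moment assumption.
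\end{abstract}

\maketitle

\section{Introduction and Main Results}

Two samples cut from the same disordered conductor have nearly the same conductance per unit volume, and homogenization theory identifies the common value. The small discrepancy between them is the joint effect of many independent defects, so one expects it to be Gaussian. This is less clear when the material contains insulating parts or nearly perfect conductors, since the current may then concentrate on a few defects. In this paper we determine when the Gaussian prediction is correct for a resistor network.

Assign to the nearest-neighbor edges $e=\langle x,y\rangle$ of $\Z^d$ i.i.d.\ conductances $a_e\in[0,\infty)$, and let $a,a'$ be two independent variables with their common law. Let $\Lambda_L:=[0,L)^d\cap\Z^d$, let $\B(\Lambda_L)$ be the set of edges with an endpoint in $\Lambda_L$, and let $\partial\Lambda_L$ be the outer vertex boundary. For $t\in\R^d$ the \emph{effective conductance} is
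\begin{equation}\label{E:Ceff}
\Ceff(t):=\min\Bigl\{\sum_{e=\langle x,y\rangle\in\B(\Lambda_L)}a_e\bigl[u(y)-u(x)\bigr]^2\colon\ u(x)=t\cdot x\text{ for }x\notin\Lambda_L\Bigr\}.
\end{equation}

The study of its fluctuations began with variance bounds of order $L^d$ for this and related quantities, by Wehr~\cite{Wehr} from below and by Naddaf and Spencer~\cite{NS} and Gloria and Otto~\cite{GO} from above. Biskup, Salvi and Wolff~\cite{BSW} proved that $L^{-d/2}(\Ceff(t)-\E\Ceff(t))$ has a Gaussian limit when $\lambda\le a\le1/\lambda$ with $\lambda$ close to one. For periodic boundary conditions and any finite contrast, asymptotic normality is due to Nolen~\cite{Nolen} (in the continuum) and Rossignol~\cite{Rossignol}. In that setting Gloria and Nolen~\cite[Proposition~1]{GN} showed that the standardized conductance is within $O(L^{-d/2}\log L)$ of the normal law in Kolmogorov distance. Duerinckx, Gloria and Otto~\cite{DGO} obtained the same rate for averages of the homogenization commutator in infinite volume; see also~\cite{AKM}. All of these limit theorems require the conductances to be bounded away from zero and infinity.

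Our standing assumptions are
\begin{equation}\label{E:standing}
d\ge2,\qquad t\ne0,\qquad \PP(a>0)>p_c(d),\qquad a\text{ is not a.s.\ constant},
\end{equation}
where $p_c(d)$ is the threshold of bond percolation. Set
\[
\alpha_d:=\max\Bigl\{\frac{2(d-1)}{3d},\,\frac{d-2}{d}\Bigr\},
\]
so that $\alpha_2=\frac13$, $\alpha_3=\frac49$ and $\alpha_d=1-\frac2d$ for $d\ge4$.

\begin{theorem}\label{T:main}
Assume \eqref{E:standing}. If
\begin{equation}\label{E:tail}
\lim_{s\to\infty}s^{\alpha_d}\,\PP(a>s)=0,
\end{equation}
then there is $\sigma_t^2\in(0,\infty)$ such that, with $m_L$ a median of $\Ceff(t)$,
\begin{equation}\label{E:CLT}
\frac{\Ceff(t)-m_L}{|\Lambda_L|^{1/2}}\ \overset{\mathrm{law}}{\underset{L\to\infty}\longrightarrow}\ \NN(0,\sigma_t^2).
\end{equation}
If \eqref{E:tail} fails, then there are no constants $m_L$ for which the left-hand side converges to a normal law.
\end{theorem}

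The same proof identifies when the variance converges.

\begin{corollary}\label{C:var}
Assume \eqref{E:standing}. If $\E[(a\wedge a')^2]<\infty$, in particular if $\E a<\infty$, then \eqref{E:CLT} holds with $m_L=\E\Ceff(t)$ and $|\Lambda_L|^{-1}\Var(\Ceff(t))\to\sigma_t^2$. Otherwise $\Ceff(t)$ is not square integrable.
\end{corollary}

With more moments we get the rate familiar from sums of independent variables.

\begin{theorem}\label{T:BE}
Assume \eqref{E:standing} and $\E[(a\wedge a')^p]<\infty$ for some $p>4$; the latter holds if $\E a^{2+\epsilon}<\infty$ for some $\epsilon>0$. Then there is $C<\infty$ such that, for all large $L$,
\[
\sup_{z\in\R}\,\biggl|\,\PP\biggl(\frac{\Ceff(t)-\E\Ceff(t)}{\Var(\Ceff(t))^{1/2}}\le z\biggr)-\PP\bigl(\NN(0,1)\le z\bigr)\biggr|\le\frac{C}{|\Lambda_L|^{1/2}}.
\]
\end{theorem}

\begin{remarks}
(1) All three statements cover elliptic laws of any contrast, as well as Bernoulli percolation with any parameter in $(p_c,1)$. No negative moment of $a$ is needed.

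(2) Condition \eqref{E:tail} comes from the boundary. There are of order $L^{d-1}$ three-edge paths, and of order $L^{d-2}$ two-edge paths, that join boundary vertices of different voltage. The condition says that none of them is likely to have conductance of order $L^{d/2}$. Once such short circuits are subtracted, the CLT holds with no tail condition. This is Theorem~\ref{T:bulk}, which also gives a formula for $\sigma_t^2$.

(3) As in \cite{BSW}, we treat only boxes and linear data. We give no rate for the convergence of the variance, which \cite{GN} does in the elliptic periodic case.
\end{remarks}

From \cite{BSW} we take the stationary martingale approximation, the rank-one perturbation formula, and the idea (going back to \cite{NS}) of obtaining integrability from a Meyers estimate. In \cite{BSW} that estimate is proved by perturbing the Laplacian edge by edge, which forces the contrast to be small. We instead perturb the Laplacian above a random scale, at which the network has homogenized up to a small fixed error. No rate of homogenization is needed for this. The same estimate removes the logarithm in Theorem~\ref{T:BE}: it lets us treat the mixed gradient of the Green function as a bounded operator, instead of summing its absolute value.

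There is much related work on regularity. For elliptic coefficients, large-scale Calder\'on--Zygmund estimates appear in \cite{ArDa,AKM,GNO}, and their annealed form, with applications to fluctuations, in \cite{DO}; see \cite{BFJR} for regularity on domains. We borrow the device of a Lipschitz minimal radius from \cite{GNO}. That coarse graining brings the contrast close to one is the theme of Armstrong and Kuusi~\cite{AK}. Armstrong and Dario~\cite{AD} and Dario~\cite{Dario} proved large-scale regularity and corrector bounds for conductances in $\{0\}\cup[\lambda,1]$, and our coarsened functions resemble theirs. Andres and Neukamm~\cite{AN} and Gloria and Qi~\cite{GQ} bound correctors when $a$ and $1/a$ have enough moments. To our knowledge, no central limit theorem for the effective conductance was available in these degenerate models.

\section{Key ingredients}\label{S:key}

This section states the propositions from which the main results follow. We fix $t$, assume \eqref{E:standing} and write $\Lambda:=\Lambda_L$, with $L\ge2$, and $\bar\Lambda:=[-1,L]^d\cap\Z^d$. Constants $c,C$ may depend on $d$, $t$, the law of $a$ and the exponents involved, but not on $L$. Distances are in the supremum norm and $B(x,r):=\{y\in\Z^d\colon|y-x|\le r\}$. A configuration of conductances is denoted by $\omega$.

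Each edge $e=(x,i)$ is oriented from $e_-:=x$ to $e_+:=x+\he_i$, and $\nabla f(e):=f(e_+)-f(e_-)$. A \emph{field} is a real function on edges; a vector $t$ is identified with the field $(x,i)\mapsto t_i$. Sums of a field along a path carry the signs given by the orientation. We write
\[
\langle\xi,\zeta\rangle:=\sum_{e\in\B(\Lambda)}\xi(e)\zeta(e),\qquad
\langle\xi,\zeta\rangle_a:=\langle a\xi,\zeta\rangle,\qquad
|\xi|_a(x):=\Bigl(\sum_{e\ni x}a_e\xi(e)^2\Bigr)^{1/2},
\]
and $\|\xi\|_a^2:=\langle\xi,\xi\rangle_a$. The space of functions vanishing off $\Lambda$ is $\VV$. For a random function on $\bar\Lambda$ or on $\B(\Lambda)$ we set $\|f\|_{\Lambda,p}:=(L^{-d}\sum\E|f|^p)^{1/p}$.

\subsection{Backbone and pockets}
Given $\lambda\in(0,1)$, call an edge \emph{open} if $a_e>0$, \emph{moderate} if $\lambda\le a_e\le1/\lambda$ and \emph{heavy} if $a_e>1/\lambda$. For small $\lambda$ the moderate edges have a unique infinite cluster, the \emph{backbone}, with vertex set $\CC$. The \emph{pocket} $\Pk(x)$ consists of $x$ and the vertices joined to it by open edges that are not in the backbone. Thus heavy edges lie inside pockets, an open edge leaving a pocket is a backbone edge, and every finite open cluster is a pocket. Let $\Lambda^\circ$ be the union of the pockets contained in $\Lambda$. Decompositions of this kind come from the study of random walks \cite{BP,Mathieu,ABDH}.

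We call a random object \emph{almost local} if, for each $n$, it agrees with a function of the conductances in $B(0,n)$ outside an event whose probability decays faster than any power of $n$.

\begin{proposition}\label{P:geom}
For $\lambda$ small enough there exist a map $\pi\colon\Z^d\to\CC$ that is constant on pockets, self-avoiding backbone paths $\gamma_e$ from $\pi(e_-)$ to $\pi(e_+)$, and a $\frac12$-Lipschitz function $R\colon\Z^d\to[2,\infty)$, all shift covariant, with the following properties. The objects $\pi(0)$, $\gamma_{(0,i)}$, $R(0)$ are almost local and $R(0)$ has all moments. If $y$ equals $x$ or is a neighbor of $x$, then:
\begin{enumerate}
\item $B(x,R(x))$ contains $\Pk(y)$, $\pi(y)$ and the paths $\gamma_e$ with $e\ni x$.
\item Backbone paths inside $B(x,R(x))$ join $\pi(x)$ to every vertex of $\Pk(y)\cap\CC$, and to some vertex of each coordinate half-space that meets $\Pk(y)$.
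\end{enumerate}
\end{proposition}

We fix such a $\lambda$. Two consequences will be used often. If $z\in B(x,R(x))$, then $R(z)$ and $R(x)$ agree up to a factor of two. If $y\notin\Lambda^\circ$, then (2) joins $\pi(x)$ to a vertex outside $\Lambda$.

\subsection{Splitting off a boundary term}
Let $\Cbd$ be the minimum in \eqref{E:Ceff} when only heavy edges are kept in the sum, and set
\[
\Cbk:=\Ceff-\Cbd .
\]
Let $u_0$ be a minimizer for $\Cbd$. Let $\xi_0:=\nabla u_0$ on the non-heavy edges of $\B(\Lambda)$ and $\xi_0:=0$ elsewhere. The Euler--Lagrange equation for $u_0$ gives $\|\nabla(u_0+v)\|_a^2=\Cbd+\|\xi_0+\nabla v\|_a^2$ for $v\in\VV$. Hence
\begin{equation}\label{E:bulk}
\Cbk=\min_{v\in\VV}\|\xi_0+\nabla v\|_a^2,
\end{equation}
and $v$ is optimal here exactly when $u:=u_0+v$ is optimal in \eqref{E:Ceff}.

This holds for any choice of $u_0$. Unless stated otherwise, we take $u_0(x):=t\cdot\pi(x)$ at those $x\in\Lambda$ that are not joined to $\partial\Lambda$ by heavy edges. The other values are determined, and the maximum principle gives $|u_0(x)-t\cdot x|\le CR(x)$. Consequently,
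\begin{equation}\label{E:xi0}
|\xi_0|_a\le CR,\qquad\text{and}\qquad \xi_0(e)=\nabla u_0(e)=\nabla(t\cdot\pi)(e)\ \text{ if }e_\pm\in\Lambda^\circ.
\end{equation}

An \emph{increment bound} for a random variable $X$ is a family $(M_e)_{e\in\B(\Lambda)}$ of $[0,\infty]$-valued random variables such that $|X(\omega)-X(\tilde\omega)|\le M_e(\omega)+M_e(\tilde\omega)$ whenever $\omega$ and $\tilde\omega$ differ only at $e$.

\begin{proposition}\label{P:bd}
(1) Under \eqref{E:tail} there are constants $m'_L$ with $L^{-d/2}(\Cbd-m'_L)\to0$ in probability.

(2) If $p\ge2$ and $\E[(a\wedge a')^p]<\infty$, then $\Cbd\in L^p(\PP)$, and it has an increment bound with $\sum_e\E M_e^p\le CL^{d-1}$.
\end{proposition}

\subsection{Input from homogenization}
For a field $\xi$ on $\B(\Lambda)$, extended by zero, let $\Pi\xi:=\nabla v$, where $v\in\VV$ minimizes $\|\xi-\nabla v\|_a$. This determines $\Pi\xi$ on open edges, and $\Pi$ is an orthogonal projection for $\langle\cdot,\cdot\rangle_a$. The optimal field in \eqref{E:bulk} is $(1-\Pi)\xi_0$.

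\begin{proposition}[Meyers estimate]\label{P:Meyers}
Let $2\le p<p_1<\infty$. For all $L$ and all random fields $\xi$ on $\B(\Lambda)$, which may depend on additional randomness,
\[
\bigl\|\,|\Pi\xi|_a\bigr\|_{\Lambda,p}\le C\,\bigl\|\,|\xi|_a\bigr\|_{\Lambda,p_1}.
\]
\end{proposition}

Let $\HH$ be the Hilbert space of stationary (that is, shift-covariant) fields with
$\|\xi\|_\HH^2:=\sum_i\E[a_{(0,i)}\xi(0,i)^2]<\infty$. Fields that agree on open edges are identified. Let $\mathcal A_t$ be the set of elements of $\HH$ of the form $t+\nabla\phi$, where $\phi$ is a stationary function, not necessarily integrable.

\begin{proposition}[Harmonic field]\label{P:harm}
The set $\mathcal A_t$ is not empty. The element $h_t$ of least norm in its closure satisfies $\|h_t\|_\HH^2=\bar a\,t\cdot t$ for a constant $\bar a>0$, and
\[
L^{-d}\,\E\bigl\|(1-\Pi)\xi_0-h_t\bigr\|_a^2\underset{L\to\infty}\longrightarrow0.
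\]
\end{proposition}

For elliptic laws, $h_t$ is the gradient of the usual harmonic coordinate in direction $t$.

\subsection{Perturbation of one edge and variance formula}
Let $\omega'=(a'_e)$ be an independent copy of $\omega$. Let $\omega^e$ be $\omega$ with $a_e$ replaced by $a_e'$, and put $\Delta_eX:=X(\omega^e)-X(\omega)$. Define $\hat h(e,\omega)$ as the sum of $h_t$ along an open path from $e_-$ to $e_+$, and as zero if there is no such path. The choice of path is immaterial, since $h_t$ is a limit of gradients. Set
\[
D_e:=(a'_e-a_e)\,\hat h(e,\omega)\,\hat h(e,\omega^e).
\]

\begin{proposition}\label{P:incr}
The variable $\Cbk$ has an increment bound with $\sup_L\|M\|_{\Lambda,p}<\infty$ for all $p<\infty$. The variables $D_e$ have all moments, and $\|\Delta\Cbk-D\|_{\Lambda,2}\to0$ as $L\to\infty$. Moreover, with $0/0:=0$,
\begin{equation}\label{E:Dlower}
\sgn(a'_e-a_e)\,D_e\ge\frac{|a'_e-a_e|}{a_e\vee a_e'}\,a_e\,h_t(e)^2\qquad\text{a.s.}
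\end{equation}
\end{proposition}

As in \cite{BSW}, order the edges $(x,i)$ lexicographically and let $\FF_e:=\sigma(a_b\colon b\preceq e)$.

\begin{theorem}[Bulk CLT and limiting variance]\label{T:bulk}
Under \eqref{E:standing} alone, $L^{-d/2}(\Cbk-\E\Cbk)$ converges in law to $\NN(0,\sigma_t^2)$ and its variance converges to $\sigma_t^2$, where
\[
\sigma_t^2=\sum_{i=1}^d\E\Bigl[\E\bigl(D_{(0,i)}\big|\FF_{(0,i)}\bigr)^2\Bigr]\in(0,\infty).
\]
\end{theorem}

\subsection{Perturbation of two edges}
For Theorem~\ref{T:BE} we need sums of products of increments to concentrate.

\begin{proposition}\label{P:second}
Assume $\E[(a\wedge a')^p]<\infty$ for some $p>4$. Let $X_e=(a^1_e,a^2_e,a^3_e,a^4_e,\varepsilon_e)$ be independent random vectors indexed by the edges, where $|\varepsilon_e|\le1$ and each $a^j_e$ has the law of $a$. Let $U_e$ be the change of $\Ceff$ in the configuration $a^1$ when $a^1_e$ is replaced by $a^2_e$. Define $V_e$ in the same way from $a^3$ and $a^4$. Then
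\[
\Var\Bigl(\sum_{e\in\B(\Lambda)}\varepsilon_eU_eV_e\Bigr)\le CL^d,
\]
where $C$ does not depend on how the components of $X_e$ are coupled.
\end{proposition}

\subsection{Organization}
Section~\ref{S:CLT} derives all the theorems from the propositions above. Section~\ref{S:Meyers} proves Propositions~\ref{P:Meyers} and~\ref{P:harm}, and Section~\ref{S:pert} proves Propositions~\ref{P:incr} and~\ref{P:second}. The percolation arguments behind Propositions~\ref{P:geom} and~\ref{P:bd} are in Section~\ref{S:perc}, which does not rely on Sections~\ref{S:CLT}--\ref{S:pert}.

\section{Proof of the limit theorems}\label{S:CLT}

\subsection{Convergence to the normal law}

\begin{proof}[Proof of Theorem~\ref{T:bulk}]
By \eqref{E:bulk} and \eqref{E:xi0}, $\Cbk$ has all moments. It depends only on the conductances in $\B(\Lambda)$, so $\Cbk-\E\Cbk$ is the sum over $e\in\B(\Lambda)$ of the martingale increments $-\E(\Delta_e\Cbk|\FF_e)$. Put $Z_e:=-\E(D_e|\FF_e)$. Exchanging $a_e$ and $a'_e$ reverses the sign of $D_e$, so the $Z_e$ are martingale increments as well. Orthogonality, Jensen's inequality and Proposition~\ref{P:incr} give
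\[
L^{-d}\,\E\Bigl(\Cbk-\E\Cbk-\sum_{e\in\B(\Lambda)}Z_e\Bigr)^2\le\|\Delta\Cbk-D\|_{\Lambda,2}^2\longrightarrow0 .
\]
The order is shift invariant, so $(Z_e)$ is stationary and square integrable. Hence $L^{-d}\sum_eZ_e^2\to\sigma_t^2$ in $L^1$ by the ergodic theorem, and $L^{-d}\,\E\max_eZ_e^2\to0$. These two facts are sufficient for the martingale central limit theorem \cite{McLeish}. Both convergence claims follow.

Suppose $\sigma_t^2=0$. Then $Z_e=0$ for every $e$, and the same exchange gives
\[
0=\E[Z_e\arctan a_e]=\tfrac12\,\E\bigl[D_e(\arctan a'_e-\arctan a_e)\bigr].
\]
By \eqref{E:Dlower} the integrand is non-negative, so $D_e=0$ a.s. Given $\omega$, the event $a'_e\ne a_e$ has positive probability. Thus \eqref{E:Dlower} forces $h_t=0$ in $\HH$, which contradicts Proposition~\ref{P:harm}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Under \eqref{E:tail}, Theorem~\ref{T:bulk} and Proposition~\ref{P:bd}(1) give \eqref{E:CLT} with centering $\E\Cbk+m_L'$. The limit has zero as its only median, so this centering is within $o(L^{d/2})$ of any median of $\Ceff$.

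For the converse, choose $i$ with $|t_i|=|t|$ and any $i'\ne i$. Along the face $\{x_{i'}=0\}$ there are $cL^{d-1}$ edge-disjoint paths $(x-\he_{i'},\,x,\,x+\he_i,\,x+\he_i-\he_{i'})$. Along a suitable intersection of two faces there are $L^{d-2}$ edge-disjoint paths $(x\pm\he_i,\,x,\,x\pm\he_{i'})$ whose ends differ in voltage by $|t_i|+|t_{i'}|$. In both families, each path joins two vertices of $\partial\Lambda$ whose voltages differ by at least $|t|$. By the definition of $\alpha_d$, one of the families consists of $cL^\ell$ paths with $j$ edges each, where $j\alpha_d=2\ell/d$.

If \eqref{E:tail} fails, then $\PP(a>s)\ge cs^{-\alpha_d}$ along a sequence $s\to\infty$. Fix $\kappa\ge1$ and let $L:=\lfloor(s/\kappa)^{2/d}\rfloor$ along this sequence. The number $N$ of paths in the family whose conductances all exceed $s$ is binomial, with mean
\[
\mu\ge cL^\ell s^{-2\ell/d}\ge c\kappa^{-2}.
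\]
Obtain $\tilde\omega$ from $\omega$ by choosing one of the paths uniformly and resampling its conductances conditionally on exceeding $s$. The law of $\tilde\omega$ has density $N/\mu$. With probability tending to one, the old conductances on the chosen path are at most $s/2$. In that case the energy of every competitor in \eqref{E:Ceff} increases by at least $\frac s2\cdot\frac{|t|^2}3$, and so
\[
\Ceff(\tilde\omega)\ge\Ceff(\omega)+2c_0\kappa L^{d/2},\qquad c_0:=|t|^2/12 .
\]
Suppose that $W_L:=L^{-d/2}(\Ceff-m_L)$ converges in law to a normal variable $W$. If $\kappa$ is large, then for all large $s$ in our sequence the Cauchy--Schwarz inequality gives
\[
\tfrac12\le\PP\bigl(W_L(\tilde\omega)\ge c_0\kappa\bigr)=\E\bigl[\tfrac N\mu\one_{\{W_L\ge c_0\kappa\}}\bigr]\le(1+\mu^{-1})^{1/2}\,\PP(W_L\ge c_0\kappa)^{1/2}.
\]
Hence $\PP(W\ge c_0\kappa)\ge c\kappa^{-2}$ for all large $\kappa$, which is impossible for a normal law.
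\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:var}]
If $\E[(a\wedge a')^2]<\infty$, then Proposition~\ref{P:bd}(2) and the Efron--Stein inequality $\Var X\le\frac12\sum_e\E(\Delta_eX)^2$ give $\Var(\Cbd)\le CL^{d-1}$. Now apply Theorem~\ref{T:bulk}. The condition $\E a<\infty$ suffices because $(a\wedge a')^2\le aa'$. Finally, a two-edge path as above, with edges $e$ and $b$, shows that $\Ceff\ge\frac12|t|^2(a_e\wedge a_b)$. This proves the last claim.
\end{proof}

\subsection{The rate of convergence}
We use Chatterjee's form of Stein's method \cite{Chatterjee}. It was adapted to the Kolmogorov distance by Lachi\`eze-Rey and Peccati \cite{LRP}, and the symmetrization that disposes of the remainder is due to Shao and Zhang \cite{SZ}. We include the short argument.

\begin{proof}[Proof of Theorem~\ref{T:BE}]
For $\tau\in[0,1]$, let $\omega^\tau$ take the value $a_e'$ with probability $\tau$ and the value $a_e$ otherwise, independently for each $e$. Let $V^\tau_e$ be the change of $\Ceff$ when the conductance of $e$ goes from $a_e$ to $a'_e$, the other edges being as in $\omega^\tau$. It changes sign when $a_e$ and $a_e'$ are exchanged. For a square-integrable function $X$ of the conductances in $\B(\Lambda)$, differentiating $\E[X(\omega)\Ceff(\omega^\tau)]$ in $\tau$ therefore gives
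\begin{equation}\label{E:cov}
\Cov(X,\Ceff)=-\int_0^1\sum_e\E[XV_e^\tau]\,d\tau=\frac12\int_0^1\sum_e\E[\Delta_eX\,V^\tau_e]\,d\tau .
\end{equation}
Let $\varsigma^2:=\Var(\Ceff)$, $W:=(\Ceff-\E\Ceff)/\varsigma$ and
\[
S_\tau:=\frac12\sum_e\Delta_e\Ceff\;V_e^\tau,\qquad S'_\tau:=\frac12\sum_e\Delta_e\Ceff\;|V_e^\tau| .
\]
Then $\int_0^1\E S_\tau\,d\tau=\varsigma^2$ by \eqref{E:cov}, and $\E S'_\tau=0$ by the exchange.

Let $f$ be the bounded solution of $f'(w)-wf(w)=\one_{\{w\le z\}}-\PP(\NN(0,1)\le z)$. By \cite[Lemma~2.3]{CGS}, $|f'|\le1$, and $wf(w)$ is increasing and at most one in absolute value. The function $\chi(w):=wf(w)+\one_{\{w>z\}}$ is thus increasing, $|\chi|\le2$, and $|f'(w)-f'(w')|\le|\chi(w)-\chi(w')|$. It follows that
\[
\bigl|\Delta_ef(W)-f'(W)\Delta_eW\bigr|\le\Delta_eW\,\Delta_e\chi(W).
\]
We insert this into \eqref{E:cov} with $X=f(W)$. One more exchange gives
\[
\frac12\sum_e\E\bigl[\Delta_e\Ceff\,|V^\tau_e|\,\Delta_e\chi(W)\bigr]=-2\,\E[\chi(W)S'_\tau],
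\]
and we obtain
\[
\bigl|\E[f'(W)-Wf(W)]\bigr|\le\varsigma^{-2}\int_0^1\bigl(\Var(S_\tau)^{1/2}+4\Var(S'_\tau)^{1/2}\bigr)\,d\tau .
\]
Since $\Ceff$ is non-decreasing in each conductance, $|V_e^\tau|=\sgn(a'_e-a_e)V^\tau_e$. Both $S_\tau$ and $S_\tau'$ are therefore of the form treated in Proposition~\ref{P:second}: take $a^1=\omega$, $a^2=\omega'$, $a^3=\omega^\tau$, let $a^4_e$ be the one of $a_e,a_e'$ not selected by $\omega^\tau$, and put the signs into $\varepsilon_e$. Their variances are at most $CL^d$, uniformly in $\tau$. Corollary~\ref{C:var} gives $\varsigma^2\ge cL^d$ for large $L$, and the claim follows.
\end{proof}

\section{The Meyers estimate without ellipticity}\label{S:Meyers}

We first bound the local energy of a solution by the oscillation of a coarsened version of it. We then construct approximate correctors. These show that the coarsened solution nearly solves a Poisson equation for the ordinary Laplacian.

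\subsection{Coarsening and a Caccioppoli inequality}
In this subsection $\Lambda$ may also be $\Z^d$. Let $T\xi(e)$ be the sum of $\xi$ along $\gamma_e$, so that $T\nabla f=\nabla(f\circ\pi)$. For $f\in\VV$ define
\[
\check f:=\one_{\Lambda^\circ}\,f\circ\pi\in\VV .
\]
Then $\nabla\check f=T_\Lambda\nabla f$, where $T_\Lambda\xi(e)$ is defined as follows. It equals $T\xi(e)$ if both endpoints of $e$ are in $\Lambda^\circ$, and zero if neither is. If only the endpoint $x$ is in $\Lambda^\circ$, it is the suitably oriented sum of $\xi$ along a self-avoiding backbone path in $B(x,R(x))$ between $\pi(x)$ and $\Lambda^c$. Both $T\xi$ and $T_\Lambda\xi$ vanish on open edges outside the backbone. The adjoints $T^*$ and $T_\Lambda^*$, taken with respect to counting measure, produce fields supported on the backbone.

Write $[f]_{x,r,q}$ for the $L^q$-norm of $f$ under the uniform probability measure on $B(x,r)$, and omit $q$ when $q=2$. Let $k_0:=4d(d+2)$ and call $(x,r)$ \emph{regular} if $[R]_{x,10r,k_0}\le2\|R(0)\|_{L^{k_0}(\PP)}$. In that case
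\begin{equation}\label{E:reg}
[R^d]_{x,10r,4d}\le C\qquad\text{and}\qquad\max_{B(x,10r)}R^{d+2}\le Cr^{1/4}.
\end{equation}
Suppose that $v\in\VV$ and a field $\xi$ satisfy
\begin{equation}\label{E:eq}
\langle\nabla v,\nabla w\rangle_a=\langle\xi,\nabla w\rangle_a\qquad\text{for all finitely supported }w\in\VV .
\end{equation}
Put $g:=|\nabla v|_a$ and $\osc(x,r):=r^{-1}[\check v-c_{x,r}]_{x,5r,1}$, where $c_{x,r}$ is the mean of $\check v$ over $B(x,5r)$.

\begin{lemma}\label{L:Cacc}
For each $\epsilon>0$ there are $r_\epsilon$ and $C_\epsilon$ such that, if $(x,r)$ is regular and $r\ge r_\epsilon$,
\[
[g]_{x,r}\le\epsilon\,[g]_{x,10r}+C_\epsilon\bigl(\osc(x,r)+[\,|\xi|_a]_{x,10r}\bigr).
\]
\end{lemma}

\begin{proof}
By \eqref{E:reg} we may assume $R\le r/2$ on $B(x,10r)$. Let $Sg(y):=\sum_{z\in B(y,R(y))}g(z)$. Summing $\nabla v$ along the paths of Proposition~\ref{P:geom} gives
\begin{equation}\label{E:paths}
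|\nabla\check v(e)|\le C\bigl(Sg(e_-)+Sg(e_+)\bigr),\qquad |v-\check v|\le C\,Sg\ \text{ on }\CC .
\end{equation}
A vertex $z$ lies in $B(y,R(y))$ for at most $CR(z)^d$ vertices $y$, and all of these have $R(y)\le2R(z)$. So Jensen's inequality yields
\begin{equation}\label{E:Sg}
[Sg]_{x,5r,q}\le C[R^dg]_{x,10r,q},\qquad1\le q\le2 .
\end{equation}

Let $\eta$ be a $1/r$-Lipschitz function with values in $[0,1]$, equal to one on $B(x,2r)$ and to zero off $B(x,3r)$. Since $|y-\pi(y)|\le R(y)\le2R(\pi(y))$, the function $\eta\circ\pi$ equals one on $B(x,r+1)$ and vanishes off $B(x,4r)$. On open edges, its gradient is supported on the backbone and bounded by $CR/r$.

Let $c_*:=c_{x,r}$ if $B(x,4r)\subset\Lambda$, and $c_*:=0$ otherwise. In the second case $\check v$ vanishes on a fixed fraction of $B(x,5r)$. So in both cases $[\check v-c_*]_{x,5r,1}\le Cr\osc(x,r)$, and $w:=(\eta\circ\pi)(v-c_*)$ is admissible in \eqref{E:eq}. The discrete product rule and \eqref{E:paths} give
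\begin{equation}\label{E:Cacc1}
[g]_{x,r}^2\le C[g]_{x,10r}[\,|\xi|_a]_{x,10r}+\frac Cr\Bigl[(g+|\xi|_a)\,R\,\bigl(|\check v-c_*|+Sg\bigr)\Bigr]_{x,5r,1}.
\end{equation}

Define $q$ by $\frac1q=\frac12+\frac1{4d}$. H\"older's inequality and \eqref{E:reg}, \eqref{E:Sg} show that
\[
[R\,Sg]_{x,5r}\le Cr^{1/4}[g]_{x,10r},\qquad [Sg]_{x,5r,q}\le C[g]_{x,10r},
\]
and that $[(g+|\xi|_a)R]_{x,5r,q}\le C[g+|\xi|_a]_{x,10r}$. The conjugate exponent $q'$ is smaller than the Sobolev exponent $q^*$, because $\frac1{q'}=\frac12-\frac1{4d}$ and $\frac1{q^*}=\frac12-\frac3{4d}$. Interpolate between $L^1$ and $L^{q^*}$, and apply the Sobolev inequality in the cube together with \eqref{E:paths}. For any $\epsilon'>0$ this gives
\[
r^{-1}[\check v-c_*]_{x,5r,q'}\le\epsilon'[g]_{x,10r}+C_{\epsilon'}\osc(x,r).
\]
The right-hand side of \eqref{E:Cacc1} is therefore at most
\[
C\,[g+|\xi|_a]_{x,10r}\Bigl((\epsilon'+r^{-3/4})[g]_{x,10r}+[\,|\xi|_a]_{x,10r}+C_{\epsilon'}\osc(x,r)\Bigr).
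\]
Young's inequality finishes the proof.
\end{proof}

\subsection{Approximate correctors}
We need a form of the Weyl decomposition (cf.\ \cite{JKO}) for the weighted space $\HH$. Its use with local functions is in the spirit of Varadhan's non-gradient method~\cite{Varadhan}.

A \emph{local potential} is a stationary function $\phi$ such that, for some $n$, $\phi(z)$ is bounded by $n$, depends only on the conductances in $B(z,n)$, and vanishes if an edge at $z$ has conductance above $n$. A \emph{local circulation} is a shift-covariant family $(\Gamma_z)_{z\in\Z^d}$ of divergence-free fields such that, for some $n$, $\Gamma_z$ is bounded by $n$, depends only on the conductances in $B(z,n)$, and is supported on edges of $B(z,n)$ with conductance at least $1/n$. Let $\GG$ be the closure in $\HH$ of the fields $\nabla\phi$, and $\ZZ$ the closure of the fields $a^{-1}\sum_z\Gamma_z$.

By stationarity, $(\xi,\nabla\phi)_\HH$ is the expectation of $\phi(0)$ times the net flow of $a\xi$ into the origin. Similarly, $(\xi,a^{-1}\sum_z\Gamma_z)_\HH=\E\sum_e\xi(e)\Gamma_0(e)$. Hence $\xi\perp\GG$ if and only if $a\xi$ is divergence free, and $\xi\perp\ZZ$ if and only if $\xi$ sums to zero along every open cycle. In particular $\GG\perp\ZZ$. We write
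\[
\HH=\GG\oplus\ZZ\oplus\HH_0 .
\]

\begin{lemma}\label{L:Weyl}
There is $\bar a>0$ such that, for every $t\in\R^d$, the set $\mathcal A_t$ contains $Tt$, its closure is $h_t+\GG$ with $h_t\in\HH_0$, and $\|h_t\|_\HH^2=\bar a\,t\cdot t$. Moreover,
\begin{equation}\label{E:FD}
Tt-\bar a\,a^{-1}T^*t\in\GG\oplus\ZZ .
\end{equation}
\end{lemma}

\begin{proof}
We have $|Tt|_a+|a^{-1}T^*t|_a\le CR^d$, so both fields are in $\HH$. Define $A\colon\HH\to\R^d$ by $(A\xi)_i:=\E\,T\xi(0,i)$. By stationarity $T\xi$ is integrable and $t\cdot A\xi=(\xi,a^{-1}T^*t)_\HH$. In particular, $A$ is continuous.

We first show that $A$ is injective on $\HH_0$. Let $h\in\HH_0$ with $Ah=0$, and choose $v$ with $\nabla v=h$ on open edges. Then \eqref{E:eq} holds with $\Lambda=\Z^d$ and $\xi=0$. The field $\nabla\check v=Th$ is stationary, integrable and centered. The $L^1$ ergodic theorem in each coordinate direction gives
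\[
\max_{y,z\in B(0,5r)}\E|\check v(y)-\check v(z)|=o(r),
\]
so $\osc(0,r)\to0$ in $L^1$. Almost surely, $(0,r)$ is regular for large $r$ and $[g]_{0,r}^2\to2\|h\|_\HH^2$. Lemma~\ref{L:Cacc} with $\epsilon=\frac12$ now gives $h=0$.

The field $Tt$ equals $t+\nabla\phi$ with $\phi(x)=t\cdot(\pi(x)-x)$, so it lies in $\mathcal A_t$. For any $\xi=t+\nabla\phi\in\mathcal A_t$ we have $T\xi=t+\nabla\phi'$, where $\phi'(x):=t\cdot(\pi(x)-x)+\phi(\pi(x))$ is stationary. An integrable gradient of a stationary function has mean zero, by truncation and dominated convergence. Thus $A=t$ on $\mathcal A_t$. The case $t=0$ shows that $A=0$ on $\GG$.

Elements of $\mathcal A_t$ are orthogonal to $\ZZ$. By injectivity they all have the same projection $h$ on $\HH_0$, characterized by $Ah=t$. Since $\mathcal A_t$ is stable under adding gradients of local potentials, its closure is $h+\GG$, and so $h=h_t$. It follows that $t\mapsto h_t$ is a linear bijection onto $\HH_0$. The positive definite form $\|h_t\|_\HH^2=\inf_{\xi\in\mathcal A_t}\|\xi\|_\HH^2$ is invariant under the lattice symmetries, so it equals $\bar a\,t\cdot t$. Finally, for all $s\in\R^d$,
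\[
(h_s,Tt)_\HH=(h_s,h_t)_\HH=\bar a\,s\cdot t=\bar a\,t\cdot Ah_s=\bar a\,(h_s,a^{-1}T^*t)_\HH ,
\]
which is \eqref{E:FD}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:harm}]
Only the convergence remains. Given $\epsilon>0$, write $Tt=h_t+\nabla\phi+\rho$ with a local potential $\phi$ and $\|\rho\|_\HH\le\epsilon$. We have $\Pi h_t=0$, because $ah_t$ is divergence free, and $(1-\Pi)\nabla(\one_\Lambda\phi)=0$. Since $1-\Pi$ is a contraction,
\[
\|(1-\Pi)\xi_0-h_t\|_a\le\|\xi_0-Tt\|_a+\|\nabla\phi-\nabla(\one_\Lambda\phi)\|_a+\|\rho\|_a .
\]
By \eqref{E:xi0}, only edges with $R(e_-)\ge\dist(e_-,\Lambda^c)$ contribute to the first term. So the first two terms have second moment $O(L^{d-1})$. The third has second moment at most $C\epsilon^2L^d$.
\end{proof}

\subsection{The homogenization scale}

\begin{lemma}\label{L:LD}
Let $X$ be a stationary function such that $X(0)$ is almost local and has all moments. For each $\epsilon>0$, the probability that the average of $X$ over $B(0,r)$ differs from $\E X(0)$ by more than $\epsilon$ decays faster than any power of $r$.
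\end{lemma}

\begin{proof}
Let $n:=\lceil r^{1/4}\rceil$, and let $X_n$ be the local approximation of range $n$, truncated at $\pm n$. The probability that $X\ne X_n$ somewhere in $B(0,r)$ decays faster than any power, and $\E X_n(0)\to\E X(0)$. Split $B(0,r)$ into residue classes modulo $2n+3$. Within a class the $X_n(x)$ are independent. Hoeffding's inequality bounds the probability of a deviation by $\epsilon/2$ in a class by $2\exp(-c\epsilon^2(r/n)^dn^{-2})\le2e^{-c\epsilon^2r}$. A union bound concludes the proof.
\end{proof}

Let $\delta>0$. By \eqref{E:FD} there are local potentials $\phi_i$ and local circulations $\Gamma_{i,z}$, with a common $n=n(\delta)$, such that
\begin{equation}\label{E:rho}
\rho_i:=T\he_i+\nabla\phi_i-a^{-1}\Bigl(\bar a\,T^*\he_i+\sum_z\Gamma_{i,z}\Bigr)
\qquad\text{and}\qquad Y:=\sum_{i=1}^d|\rho_i|_a
\end{equation}
satisfy $\E Y(0)^2\le\delta^2$. Note that $Y(0)$ is almost local and $Y\le C_\delta R^d$.

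Given $r_{\min}\ge10$, let $r_0(x)$ be the least integer $r_0\ge r_{\min}$ such that, for all $r\ge r_0$, the pair $(x,r)$ is regular and $[Y]_{x,r}\le2\delta$. Put
\[
r(x):=\max_y\bigl\{r_0(y)-\tfrac1{100}|x-y|\bigr\}.
\]
This function is stationary, $\frac1{100}$-Lipschitz and at least $r_0$. Lemma~\ref{L:LD}, applied to $R^{k_0}$ and $Y^2$, shows that $r_0(0)$ has all moments, and hence so does $r(0)$. In particular, the event
\[
\Omega_L:=\{r(x)\le L/10\text{ for all }x\in\bar\Lambda\}
\]
satisfies $\PP(\Omega_L^c)\le C_jL^{-j}$ for every $j$.

\subsection{Comparison with the Laplacian}
We use two facts about the lattice Laplacian $\triangle$. The first is \cite[Theorem~4.4]{BSW}: for $1<p<\infty$, the unweighted orthogonal projection onto $\{\nabla w\colon w\in\VV\}$ is bounded on $\ell^p$, uniformly in $L$. The second is the interior estimate
\begin{equation}\label{E:interior}
|\nabla\psi(y,i)|+\frac{r^{1/2}}{|y-z|^{1/2}}\bigl|\nabla\psi(y,i)-\nabla\psi(z,i)\bigr|\le C\Bigl(r\max_{B(x,4r)}|\triangle\psi|+[\nabla\psi]_{x,4r,1}\Bigr),
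\end{equation}
valid for $r\ge10$ and distinct $y,z\in B(x,2r)$. To obtain it, write $\psi$ as the potential of $-\one_{B(x,4r)}\triangle\psi$ plus a function harmonic in $B(x,4r)$. For the first part, use that the $j$-th differences of the fundamental solution are $O(|y|^{2-d-j})$ for $j=1,2$. For the second, use the difference estimates for harmonic functions. See \cite[Chapters~4 and~6]{LL}.

\begin{lemma}\label{L:quenched}
Let $p>2$. One can choose $\delta$ and $r_{\min}$ so that the following holds on $\Omega_L$. If $v\in\VV$ solves \eqref{E:eq} and $m(x):=\one_{\bar\Lambda}(x)[g]_{x,r(x)}$, then $\|m\|_{\ell^p}\le C\|\,|\xi|_a\|_{\ell^p}$.
\end{lemma}

\begin{proof}
In this proof, $C$ depends on neither $\delta$ nor $r_{\min}$, and $C_\delta$ does not depend on $r_{\min}$. Let $\MM$ be the maximal operator over cubes and let $\osc(x):=\one_{\bar\Lambda}(x)\osc(x,r(x))$.

\smallskip
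\emph{Step 1: Reduction to the oscillation.} A vertex $y\in\bar\Lambda$ lies in $B(x,r(x))$ for every $x\in\bar\Lambda\cap B(y,r(y)/2)$. On $\Omega_L$ there are at least $cr(y)^d$ such $x$, and they satisfy $r(x)\le2r(y)$. Hence
\begin{equation}\label{E:cover}
\sum_{y\in\bar\Lambda}|f(y)|\le C\sum_{x\in\bar\Lambda}[\one_{\bar\Lambda}f]_{x,r(x),1}
\end{equation}
for every $f$. Applied to $f=g^2\one_{B(x,10r(x))}$, this gives $[g]^2_{x,10r(x)}\le C\MM(m^2)(x)$. Now take $\ell^p$-norms in Lemma~\ref{L:Cacc} and use the maximal inequality in $\ell^{p/2}$. For a small fixed $\epsilon$ the first term can be absorbed. Provided $r_{\min}\ge r_\epsilon$, we get
\begin{equation}\label{E:step1}
\|m\|_{\ell^p}\le C\|\osc\|_{\ell^p}+C\|\,|\xi|_a\|_{\ell^p}.
\end{equation}

\smallskip
\emph{Step 2: A dual problem.} Choose $\theta\ge0$, supported in $\bar\Lambda$, with $\|\theta\|_{\ell^{p'}}=1$ and $\sum_x\theta(x)\osc(x)=\|\osc\|_{\ell^p}$. For $x\in\bar\Lambda$ we can write $\osc(x)=\sum_yf_x(y)\check v(y)$, where $f_x$ is supported in $B(x,5r(x))$, has sum zero, and obeys $|f_x|\le Cr(x)^{-d-1}$. Let $f:=\sum_x\theta(x)f_x$, and let $\varphi\in\VV$ solve $-\triangle\varphi=f$ in $\Lambda$. Then
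\begin{equation}\label{E:dual}
\|\osc\|_{\ell^p}=\langle\nabla\check v,\nabla\varphi\rangle .
\end{equation}
For $w\in\VV$, the Poincar\'e inequality in cubes gives
\[
|\langle\nabla w,\nabla\varphi\rangle|=\Bigl|\sum_yf(y)w(y)\Bigr|\le C\sum_x\theta(x)\,\MM|\nabla w|(x)\le C\|\nabla w\|_{\ell^p}.
\]
By the first fact above and duality, $\|\nabla\varphi\|_{\ell^{p'}}\le C$. The Lipschitz property of $r$ also gives $|f|\le Cr(x)^{-1}\MM\theta(x)$ on $B(x,4r(x))$.

Extend $\varphi$ from $\bar\Lambda$ to a function $\psi$ on $\Z^d$ by odd reflections in the faces of $\bar\Lambda$, and put $\eta_i(z):=\nabla\psi(z,i)$. Then $-\triangle\psi$ is the odd extension of $\one_\Lambda f$. Folding $\Z^d$ back onto $\bar\Lambda$ does not increase distances, and it is boundedly many-to-one on cubes of radius at most $L$. So \eqref{E:interior} yields, for $x\in\bar\Lambda$ and $y,z\in B(x,2r(x))$,
\begin{equation}\label{E:eta}
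|\eta_i(y)|\le N(x),\qquad|\eta_i(y)-\eta_i(z)|\le N(x)\Bigl(\frac{|y-z|}{r(x)}\Bigr)^{1/2}.
\end{equation}
Here $N:=C(\MM\theta+\MM|\nabla\varphi|)$, so that $\|N\|_{\ell^{p'}}\le C$. Note that $\nabla\varphi=\nabla\psi$ on $\B(\Lambda)$ and $\nabla\varphi=0$ elsewhere.

\smallskip
\emph{Step 3: A corrected test function.} Define $w\in\VV$ and, on open edges, a field $\RR$ by
\[
w:=\check\varphi+\one_\Lambda\sum_i\eta_i\phi_i,\qquad
\RR:=\nabla w-a^{-1}\Bigl(\bar a\,T_\Lambda^*\nabla\varphi+\sum_{i,z}\eta_i(z)\Gamma_{i,z}\Bigr).
\]
Each $\Gamma_{i,z}$ is divergence free and finitely supported, so it is orthogonal to $\nabla v$. Also $\langle\nabla v,T_\Lambda^*\nabla\varphi\rangle=\langle\nabla\check v,\nabla\varphi\rangle$. By \eqref{E:eq} and \eqref{E:dual},
\begin{equation}\label{E:identity}
\bar a\,\|\osc\|_{\ell^p}=\langle\xi,\nabla w\rangle_a-\langle\nabla v,\RR\rangle_a .
\end{equation}

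Fix $x\in\bar\Lambda$, write $r:=r(x)$ and $R_*:=\max_{B(x,10r)}R$, and let $y\in\bar\Lambda\cap B(x,r)$. Recall that $\nabla\check\varphi=T_\Lambda\nabla\varphi$. On an edge $e\ni y$, both $a_e^{1/2}\nabla w(e)$ and $a_e^{1/2}\RR(e)$ are linear combinations of the values $\eta_i(z)$ with $|z-y|\le2R_*+n+2$. The absolute values of the coefficients sum to at most $C_\delta R(y)^d$. Indeed, the terms with $T_\Lambda$ and $T_\Lambda^*$ occur only on moderate edges, those with $\phi_i$ only where $a_e\le n$, and those with $\Gamma_{i,z}$ only where $a_e\ge1/n$. For large $r_{\min}$, \eqref{E:reg} puts all these $z$ in $B(x,2r)$. Thus \eqref{E:eta} gives
\begin{equation}\label{E:crude}
|\nabla w|_a(y)+|\RR|_a(y)\le C_\delta R(y)^dN(x).
\end{equation}

Suppose in addition that $\dist(y,\Lambda^c)>10R_*$. Then, on edges at $y$, we may replace $T_\Lambda$ by $T$ and omit $\one_\Lambda$. Replacing each $\eta_i(z)$ by $\eta_i(y)$ turns $\RR$ into $\sum_i\eta_i(y)\rho_i$, by \eqref{E:rho}. Hence
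\[
|\RR|_a(y)\le N(x)\bigl(Y(y)+C_\delta R_*^{d+1/2}r^{-1/2}\bigr).
\]
The remaining $y\in\bar\Lambda$ make up a fraction at most $CR_*/r$ of $B(x,r)$, and for them we use \eqref{E:crude}. Together with \eqref{E:reg} and $[Y]_{x,r}\le2\delta$, this gives
\[
[\one_{\bar\Lambda}|\RR|_a]_{x,r}\le(2\delta+C_\delta r^{-1/4})N(x)\le3\delta N(x),\qquad
[\one_{\bar\Lambda}|\nabla w|_a]_{x,r}\le C_\delta N(x),
\]
once $r_{\min}$ is large enough in terms of $\delta$.

\smallskip
\emph{Step 4: Absorption.} Apply \eqref{E:cover} and the Cauchy--Schwarz inequality to the right-hand side of \eqref{E:identity}. We find
\[
\|\osc\|_{\ell^p}\le\sum_{x\in\bar\Lambda}N(x)\Bigl(C\delta\,m(x)+C_\delta[\,|\xi|_a]_{x,r(x)}\Bigr)\le C\delta\|m\|_{\ell^p}+C_\delta\|\,|\xi|_a\|_{\ell^p}.
\]
Insert this into \eqref{E:step1}. Choosing first $\delta$ small and then $r_{\min}$ large proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:Meyers}]
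Let $\nabla v=\Pi\xi$, so that \eqref{E:eq} holds, and apply Lemma~\ref{L:quenched} with exponent $p_1$. We have $g(x)\le Cr(x)^{d/2}m(x)$, and $r(0)$ has all moments. H\"older's inequality gives
\[
\|g\one_{\Omega_L}\|_{\Lambda,p}\le C\|m\one_{\Omega_L}\|_{\Lambda,p_1}\le C\|\,|\xi|_a\|_{\Lambda,p_1}.
\]
Off $\Omega_L$ we use that $\Pi$ is a contraction, so that $\max g\le\|\xi\|_a\le CL^{d/2}\|\,|\xi|_a\|_{\ell^{p_1}}$. The powers of $L$ are compensated by H\"older's inequality and the bound on $\PP(\Omega_L^c)$.
\end{proof}

\section{Perturbed minimizers}\label{S:pert}

In this section the distance between two edges is the distance between their initial vertices.

\subsection{Localization}

\begin{lemma}\label{L:short}
Let $1\le p<p_1$, and let each of $x,y$ range over $\bar\Lambda$ or $\B(\Lambda)$. Suppose that $\|\kappa_{xy}\|_{L^j(\PP)}\le C_j(1+|x-y|)^{-2d}$ for all $j$, and that $\|X_{xy}\|_{L^{p_1}(\PP)}\le\|X'_x\|_{L^{p_1}(\PP)}+\|X''_y\|_{L^{p_1}(\PP)}$. Then
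\[
\Bigl\|\sum_y\kappa_{xy}X_{xy}\Bigr\|_{\Lambda,p}\le C\bigl(\|X'\|_{\Lambda,p_1}+\|X''\|_{\Lambda,p_1}\bigr).
\]
\end{lemma}

\begin{proof}
Use the Minkowski and H\"older inequalities in $L^p(\PP)$, and then Young's convolution inequality in $x$.
\end{proof}

Let $e\in\B(\Lambda)$ and $\Pk_e:=\Pk(e_-)\cup\Pk(e_+)$. For $f\in\VV$ define $f_{[e]}:=\one_{\Pk_e}(f-c_*)\in\VV$, where $c_*:=f(\pi(e_-))$ if $\Pk_e\subset\Lambda$ and $c_*:=0$ otherwise.

\begin{lemma}\label{L:loc}
We have $\nabla f_{[e]}=\nabla f$ on edges with both endpoints in $\Pk_e$. With $x:=e_-$,
\[
\|\nabla f_{[e]}\|_a^2\le CR(x)^{2d}\sum_{y\in B(x,R(x))}|\nabla f|_a(y)^2 .
\]
\end{lemma}

\begin{proof}
Only the open edges leaving $\Pk_e$ need attention. There are at most $CR(x)^d$ of them, and they are backbone edges. If $z\in\Pk_e$ is an endpoint of one, Proposition~\ref{P:geom}(2) gives $|f(z)-c_*|\le C\sum_{y\in B(x,R(x))}|\nabla f|_a(y)$. Now apply the Cauchy--Schwarz inequality.
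\end{proof}

\subsection{One edge}\label{S:one}
Let $u$ and $u^e$ be any minimizers in \eqref{E:Ceff} for $\omega$ and $\omega^e$. Since $u-u^e\in\VV$, the energy pairing of $u$ with $u^e$ equals $\Ceff(\omega)$ in the conductances $\omega$, and $\Ceff(\omega^e)$ in the conductances $\omega^e$. Subtracting,
\begin{equation}\label{E:product}
\Delta_e\Ceff=(a_e'-a_e)\,\nabla u(e)\,\nabla u^e(e).
\end{equation}

We also need the rank-one formula of \cite[Section~5]{BSW} in a form that allows vanishing conductances. Let
\[
c_e:=\min\Bigl\{\sum_{b\ne e}a_b\nabla f(b)^2\colon f\in\VV,\ \nabla f(e)=1\Bigr\}.
\]
Note that $c_e=0$ exactly when, after deleting $e$, one endpoint of $e$ lies in an open cluster that is contained in $\Lambda$ and avoids the other endpoint. In that case $\Ceff$ does not depend on $a_e$, and $a_e\nabla u(e)=0$. Call $e$ \emph{idle} if $c_e=0$ and $a_e\wedge a_e'=0$, and then set $k_e:=0$. The cluster just mentioned is then a pocket of $\omega$ or of $\omega^e$.

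If $e$ is not idle, there is $G_e\in\VV$ with $\langle\nabla G_e,\nabla f\rangle_a=\nabla f(e)$ for all $f\in\VV$. Write $G_{eb}:=\nabla G_e(b)$. Then $G_{ee}=(a_e+c_e)^{-1}$, and we set
\begin{equation}\label{E:k}
k_e:=\frac{a_e'-a_e}{1+(a'_e-a_e)G_{ee}}=(a'_e-a_e)\,\frac{a_e+c_e}{a'_e+c_e}.
\end{equation}
Substitution into the defining equations shows that, in the configuration $\omega^e$, we may take
\begin{equation}\label{E:rankone}
u^e=u-k_e\nabla u(e)\,G_e,\qquad G^e_b=G_b-k_eG_{eb}\,G_e ,
\end{equation}
the latter whenever $G_b$ exists. By \eqref{E:product}, for all edges,
\begin{equation}\label{E:increment}
\Delta_e\Ceff=k_e\,\nabla u(e)^2 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{P:incr}]
Let $v$ be optimal in \eqref{E:bulk} and let $g:=|\nabla v|_a$. By \eqref{E:xi0} and Proposition~\ref{P:Meyers}, $\sup_L\|g\|_{\Lambda,p}<\infty$ for all $p$.

Let $\tilde\omega$ differ from $\omega$ only at $e$. Put $x:=e_-$, and take $R$ and $\Pk_e$ from $\omega$. No heavy edge of either configuration leaves $\Pk_e$. We can therefore obtain a minimizer $\tilde u_0$ for $\Cbd(\tilde\omega)$ by changing $u_0$ only on $\Pk_e$. By the maximum principle we can arrange that $|\tilde u_0-t\cdot x|\le CR(x)$ on $\Pk_e$ and at its neighbors.

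Use $\tilde u_0$ and the competitor $v-v_{[e]}$ in \eqref{E:bulk} for $\tilde\omega$. The edges that do not touch $\Pk_e$ contribute the same as for $\omega$, and the competitor has zero gradient inside $\Pk_e$. Lemma~\ref{L:loc} gives
\[
\Cbk(\tilde\omega)-\Cbk(\omega)\le M_e(\omega):=CR(x)^{2d}\Bigl(1+\sum_{y\in B(x,R(x))}g(y)^2\Bigr).
\]
By symmetry $M$ is an increment bound, and Lemma~\ref{L:short} bounds its norms.

Now let $e$ be uniform in $\B(\Lambda)$ and independent of everything else, and fix $n$. As $L\to\infty$, we have $B(e_-,n)\subset\Lambda^\circ$ with probability tending to one. On this event $\Delta_e\Cbd=0$, and $\nabla u=(1-\Pi)\xi_0$ on the open edges of $B(e_-,n)$. Proposition~\ref{P:harm} thus shows that the maximum of $a_b^{1/2}|\nabla u(b)-h_t(b)|$ over these edges tends to zero in probability.

The infinite open cluster is unique. So, outside an event whose probability tends to zero as $n\to\infty$, one of the following occurs.
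\begin{itemize}
\item The endpoints of $e$ are joined in $B(e_-,n)$ by edges of conductance at least $1/n$. We then sum $\nabla u-h_t$ along the path.
\item They are not joined by any open path, and one of them lies in an open cluster contained in $B(e_-,n)$. We then add a constant to $u$ on that cluster so that $\nabla u(e)=0$.
\end{itemize}
Hence $u$ can be chosen so that $\nabla u(e)-\hat h(e,\omega)\to0$ in probability. The same applies to $\omega^e$, and \eqref{E:product} gives $\Delta_e\Cbk-D_e\to0$ in probability. The law of $D_e$ does not depend on $L$. The bounds on $M$ and Fatou's lemma give all moments of $D_e$, and uniform integrability gives convergence in $\|\cdot\|_{\Lambda,2}$.

Finally, $(a_e+c_e)/(a'_e+c_e)\ge a_e/(a_e\vee a'_e)$ for non-idle edges, and $a_e\nabla u(e)=0$ for idle ones. By \eqref{E:k} and \eqref{E:increment}, the bound \eqref{E:Dlower} holds with $\Delta_e\Ceff$ and $\nabla u$ in place of $D_e$ and $h_t$. It survives the limit in probability.
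\end{proof}

\subsection{Two edges}
Neither $k_e$ nor $G_{eb}$ need have good moments. The next lemma shows that $|k_e|^{1/2}$ is the right normalization. Let $R_e$ be the larger of the values of $R(e_-)$ in $\omega$ and $\omega^e$, and let $B_e:=B(e_-,R_e)$. We say that $f$ is \emph{harmonic in $B_e$} if $\langle\nabla f,\nabla w\rangle_a=0$ for all $w\in\VV$ supported in $B_e$.

\begin{lemma}\label{L:dipole}
There is a field $\zeta_e$, supported on the edges of $\B(\Lambda)$ that touch $B_e$, such that $\|\zeta_e\|_a\le CR_e^d$ and
\[
|k_e|^{1/2}\,\nabla f(e)=\langle\zeta_e,\nabla f\rangle_a\qquad\text{for all }f\in\VV\text{ harmonic in }B_e .
\]
If $k_e=0$, then $\zeta_e=0$.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the energy of $f$ on the edges touching $B_e$. It suffices to show that $|k_e|\nabla f(e)^2\le CR_e^{2d}\mathcal E$, for then $\zeta_e$ can be taken to be the Riesz representative of least norm. We may assume $k_e\ne0$.

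If $a_e'>a_e$, then $k_e\le a_e+c_e$. The definition of $c_e$ gives $(a_e+c_e)\nabla f(e)^2\le\|\nabla f_{[e]}\|_a^2$, and Lemma~\ref{L:loc} applies.

If $\beta:=a_e-a'_e>0$, then $|k_e|=\beta+\beta^2/(a_e'+c_e)$, and $\beta\nabla f(e)^2\le\mathcal E$. Apply Lemma~\ref{L:loc}, in the configuration $\omega^e$, to a minimizer for $c_e$. This produces $w\in\VV$, supported in $B_e$, with $\nabla w(e)=1$ and $\omega^e$-energy at most $CR_e^{2d}(a'_e+c_e)$. Since $\langle\nabla f,\nabla w\rangle_a=0$, the $\omega^e$-energy pairing of $f$ and $w$ equals $-\beta\nabla f(e)$. The Cauchy--Schwarz inequality and $a_e'<a_e$ give $\beta^2\nabla f(e)^2\le CR_e^{2d}(a'_e+c_e)\mathcal E$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:second}]
Let $(X^*_e)$ be an independent copy of $(X_e)$. A superscript $(b)$ will mean that $X_b$ and $X^*_b$ have been exchanged. Put $\Xi_e:=\varepsilon_eU_eV_e$. By the Efron--Stein inequality it suffices to show
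\begin{equation}\label{E:goal}
\Bigl\|\sum_e\bigl(\Xi^{(b)}_e-\Xi_e\bigr)\Bigr\|_{\Lambda,2}\le C,
\end{equation}
where the norm is taken in the variable $b$.

\smallskip
\emph{Step 1: The kernel.} We work in the configuration $\omega=a^1$. Let $k_e,\zeta_e$ refer to the change of $a^1_e$ into $a^2_e$, and let $k_b^*,\zeta_b^*$ refer to the change of $a^1_b$ into $a^{1*}_b$. Each configuration obtained by such changes at one or two given edges has law $\PP$. Put
\[
s_e:=\sgn k_e,\qquad q_e:=|k_e|^{1/2}\nabla u(e),\qquad K_{eb}:=\langle\zeta^*_b,\Pi\zeta_e\rangle_a ,
\]
and define $s_b^*,q_b^*$ in the same way. Then $U_e=s_eq_e^2$, and $|K_{eb}|\le\|\zeta_e\|_a\|\zeta_b^*\|_a$ has bounded moments of every order.

For any random $(w_e)$ we have $\sum_eK_{eb}w_e=\langle\zeta_b^*,\Pi\sum_ew_e\zeta_e\rangle_a$. By Lemma~\ref{L:dipole}, the maps $w\mapsto\sum_ew_e\zeta_e$ and $\xi\mapsto\langle\zeta_b^*,\xi\rangle_a$ are dominated by kernels to which Lemma~\ref{L:short} applies. Combining this with Proposition~\ref{P:Meyers} gives the first of the bounds
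\begin{equation}\label{E:K}
\Bigl\|\sum_eK_{eb}w_e\Bigr\|_{\Lambda,q}\le C\|w\|_{\Lambda,q_1},\qquad
\Bigl\|\sum_eK_{eb}^2|w_e|\Bigr\|_{\Lambda,q}\le C\|w\|_{\Lambda,q_1},\qquad2\le q<q_1 .
\end{equation}
For the second, apply the first with exponents $2q<2q_1$ to $\pm|w_e|^{1/2}$, where the signs are independent and fair, and use Jensen's inequality in the signs.

We mark with a tilde the corresponding objects built from $a^3$ and $a^4$. Let
\[
J_e:=|q_e|+|\tilde q_e|,\qquad J_b^*:=|q_b^*|+|\tilde q^*_b|,\qquad\kappa_{eb}:=K_{eb}^2+\tilde K_{eb}^2 .
\]
By \eqref{E:increment} and the increment bounds of Propositions~\ref{P:bd}(2) and~\ref{P:incr},
\begin{equation}\label{E:J}
\|J\|_{\Lambda,2p}+\|J^*\|_{\Lambda,2p}\le C,\qquad\text{where }2p>8 .
\end{equation}

\smallskip
\emph{Step 2: Expansion for distant edges.} For $e\ne b$, consider the eight configurations obtained from $a^1$ or $a^3$ by making or omitting the changes at $e$ and at $b$. Let $\varrho$ be the largest value of $R(e_-)$ and $R(b_-)$ among them. Call the pair $(e,b)$ \emph{far} if $|e_--b_-|>3\varrho$, and call all other pairs, including $e=b$, \emph{close}. This notion is invariant under exchanging $X_b$ and $X_b^*$. The probability of being close decays faster than any power of the distance.

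For a far pair we claim that
\begin{equation}\label{E:two}
U_e^{(b)}=\frac{s_e\,(q_e-s_b^*K_{eb}\,q_b^*)^2}{\vartheta},\qquad\vartheta:=1-s_es_b^*K_{eb}^2>0,\qquad\vartheta^{(b)}=\frac1\vartheta .
\end{equation}
Idleness of either edge is witnessed by a pocket that the other edge does not touch. So it is not affected by the change at the other edge. If one of the two edges is idle, then $K_{eb}=K_{eb}^{(b)}=0$ and $U^{(b)}_e=U_e$, and \eqref{E:two} holds.

Otherwise write $\Pi\zeta_e=\nabla f$. Then $f$ is harmonic in $B_b$ and $G_b$ is harmonic in $B_e$. Two applications of Lemma~\ref{L:dipole} give
\[
K_{eb}=|k^*_b|^{1/2}\nabla f(b)=|k_b^*|^{1/2}\langle\zeta_e,\nabla G_b\rangle_a=|k_ek_b^*|^{1/2}G_{eb}.
\]
By \eqref{E:rankone}, the change at $b$ replaces $\nabla u(e)$ by $\nabla u(e)-k_b^*\nabla u(b)G_{eb}$, and $G_{ee}$ by $G_{ee}-k_b^*G_{eb}^2$. It therefore multiplies the positive number $1+(a^2_e-a^1_e)G_{ee}$ by $\vartheta$. The result is again positive, since $e$ is still not idle. The reverse change multiplies it by $\vartheta^{(b)}$, so $\vartheta\vartheta^{(b)}=1$. Moreover $k_e$ becomes $k_e/\vartheta$, and \eqref{E:increment} yields \eqref{E:two}.

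Define the linear term
\[
\ell_{eb}:=-2\varepsilon_e\bigl(s_es_b^*K_{eb}\,q_eq_b^*\,V_e+\tilde s_e\tilde s_b^*\tilde K_{eb}\,\tilde q_e\tilde q_b^*\,U_e\bigr).
\]
We claim that every far pair satisfies
\begin{equation}\label{E:rem}
\bigl|\Xi_e^{(b)}-\Xi_e-\ell_{eb}\bigr|\le C\kappa_{eb}\bigl(J_e^4+(J_b^*)^4\bigr)+C\bigl(\kappa_{eb}J_e^4\bigr)^{(b)}.
\end{equation}
If $K_{eb}^2$ and $\tilde K_{eb}^2$ are both at most $\frac14$, this follows by expanding \eqref{E:two} and its analogue for $V_e$. Suppose instead that, say, $K_{eb}^2>\frac14$. The first term on the right then bounds $|\Xi_e|+|\ell_{eb}|$. Furthermore, $|\vartheta-1|>\frac14$ implies $|\vartheta^{-1}-1|>\frac15$. Hence $\kappa_{eb}^{(b)}>\frac15$, and the second term bounds $|\Xi_e^{(b)}|$.

\smallskip
\emph{Step 3: Summation.} We split the sum in \eqref{E:goal} into three parts.

The first part is the sum of $\ell_{eb}$ over all $e$. It consists of two terms, each bounded by $2J_b^*|\sum_eK_{eb}w_e|$ or its analogue with $\tilde K$, where $w_e$ does not depend on $b$ and $|w_e|\le J_e^3$. H\"older's inequality with $\frac12=\frac18+\frac38$ and \eqref{E:K} bound its norm by $C\|J^*\|_{\Lambda,8}\|J\|_{\Lambda,2p}^3$.

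The second part is the sum of $\Xi_e^{(b)}-\Xi_e-\ell_{eb}$ over far pairs, for which we use \eqref{E:rem}. The second bound in \eqref{E:K} controls $\sum_e\kappa_{eb}J_e^4$, because $p/2>2$. With $w=1$ and H\"older's inequality, it also controls $(J_b^*)^4\sum_e\kappa_{eb}$. The sum $\sum_e(\kappa_{eb}J_e^4)^{(b)}$ has the same law as $\sum_e\kappa_{eb}J_e^4$.

The third part is the sum of $\Xi_e^{(b)}-\Xi_e-\ell_{eb}$ over close pairs. Its terms are at most
\[
C\,\one_{\{(e,b)\text{ close}\}}\bigl(1+\kappa_{eb}^{1/2}\bigr)\bigl(J_e^4+(J_e^{(b)})^4+(J_b^*)^4\bigr).
\]
Since $J_e^{(b)}$ has the law of $J_e$, Lemma~\ref{L:short} applies with exponents $2<p/2$.

By \eqref{E:J}, all three parts are bounded in $\|\cdot\|_{\Lambda,2}$. This proves \eqref{E:goal}.
\end{proof}

\section{Pockets and the boundary term}\label{S:perc}

We use three standard facts. The first two concern supercritical bond percolation; see \cite{PePi} and \cite[Sections~7.4 and~8.4]{Grimmett}. The third is the domination theorem of \cite{LSS} combined with a Peierls argument.
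\begin{enumerate}
\item[(a)] With probability at least $1-Ce^{-cn}$, the configuration restricted to $B(0,n)$ has exactly one cluster of diameter at least $n/4$, and this cluster meets all $2d$ faces. We call it the \emph{large cluster}.
\item[(b)] The probability that the cluster of the origin is finite and has diameter at least $n$ is at most $Ce^{-cn}$.
\item[(c)] Consider a site percolation with a given range of dependence and with density close enough to one. Then the component of the origin in the complement of the infinite clusters has a diameter with exponential tail.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{P:geom}]
Call $z\in\Z^d$ good if the event in (a) holds for the open edges in $B(nz,4n)$ and all open edges in this box are moderate. Taking first $n$ large and then $\lambda$ small, we ensure that the moderate edges are supercritical and that (c) applies to the good sites. The large clusters of neighboring good sites intersect. So if $z$ is in an infinite cluster of good sites, its large cluster consists of backbone edges.

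Let $x$ lie in a pocket of diameter at least $2n$, and let $z:=\lfloor x/n\rfloor$. The pocket contains a path of open non-backbone edges from $x$ to distance $n$, inside $B(nz,4n)$. If $z$ is good, this path lies in its large cluster. Hence $z$ is not in an infinite cluster of good sites. As $x$ ranges over the pocket, these $z$ form a connected set. By (c), the diameter of $\Pk(0)$ has an exponential tail.

Let $\pi(x)$ be the vertex of $\CC$ nearest to the lexicographically first vertex of $\Pk(x)$. Here and below, ties are broken lexicographically. Let $R_0(x)$ be the least $j\ge2$ such that the event in (a) holds for the moderate edges in $B(x,j)$, and such that $\Pk(y)\cup\{\pi(y)\}\subset B(x,j/2)$ for $y=x$ and its neighbors. By (a) and (b), $\dist(0,\CC)$ has an exponential tail, and therefore so does $R_0(0)$.

With $j=R_0(x)$, every vertex of $\CC\cap B(x,j/2)$ belongs to the large moderate cluster of $B(x,j)$. That cluster meets each coordinate half-space that meets $B(x,j)$, since such a half-space contains a face. Let $\gamma_e$ be a shortest backbone path from $\pi(e_-)$ to $\pi(e_+)$ inside $B(e_-,R_0(e_-))$, and let
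\[
R(x):=\max_y\bigl\{R_0(y)+2-\tfrac12|x-y|\bigr\}.
\]
Then (1) and (2) hold, $R$ is $\frac12$-Lipschitz, and $R(0)$ has an exponential tail.

It remains to check locality. Outside an event of probability $Ce^{-cj}$, two things hold. First, $R_0(y)\le(j\vee|y|)/10$ for all $y$. Second, by (b), a vertex of $B(0,2j)$ is in $\CC$ if and only if moderate edges join it to distance $j$. On this event $\pi(0)$, $\gamma_{(0,i)}$ and $R(0)$ can be computed from the conductances in $B(0,3j)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:bd}]
Let $H$ range over the clusters of heavy edges of $\B(\Lambda)$, and let $|H|$ be the number of edges in $H$. Then $\Cbd=\sum_H\beta_H$, where $\beta_H$ is the least energy on $H$ with the prescribed values on $\partial\Lambda$. Let $a_H$ be the largest $s$ such that edges of $H$ with conductance at least $s$ join two distinct vertices of $\partial\Lambda$. If $H$ has fewer than two such vertices, then $\beta_H=0$ and we put $a_H:=0$.

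Each component formed by the edges of $H$ with conductance above $a_H$ contains at most one vertex of $\partial\Lambda$. So there is a competitor that is constant on these components and takes only values prescribed on $H\cap\partial\Lambda$. This gives
\begin{equation}\label{E:betaH}
\beta_H\le C|H|^3a_H .
\end{equation}

If $a_H>s>0$, then $H$ contains a path of one of two types, with all conductances above $s$. The first type has three edges and starts in $\partial\Lambda$; there are $O(L^{d-1})$ of these. The second has two edges and both ends in $\partial\Lambda$; there are $O(L^{d-2})$ of these. Given such a path, $|H|$ is at most three plus the sizes of the heavy clusters of its vertices after the path is deleted. These sizes are independent of the conductances on the path. They have all moments, because heavy clusters lie in pockets. Hence, for every $j$,
\begin{equation}\label{E:nu}
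\E\sum_H|H|^j\one_{\{a_H>s\}}\le C_j\,\nu(s),\qquad\nu(s):=L^{d-1}\PP(a>s)^3+L^{d-2}\PP(a>s)^2 .
\end{equation}

For $\bar s\in(0,\infty]$ let $X:=\sum_H\beta_H\one_{\{a_H\le\bar s\}}$. Let $M_e$ be the part of this sum that comes from the (at most two) clusters containing an endpoint of $e$. A change of $a_e$ affects no other cluster, so $M$ is an increment bound for $X$. By \eqref{E:betaH} and \eqref{E:nu},
\begin{equation}\label{E:Mp}
\sum_e\E M_e^p\le C\,\E\sum_H|H|^{3p+1}a_H^p\one_{\{a_H\le\bar s\}}\le C\int_0^{\bar s}s^{p-1}\nu(s)\,ds .
\end{equation}
Taking $\bar s=\infty$ proves (2), since $\nu(s)\le2L^{d-1}\PP(a\wedge a'>s)$ and $0\le\Cbd\le\sum_eM_e$.

For (1), take $p=2$ and $\bar s=L^{d/2}$. Condition \eqref{E:tail} says precisely that
\[
\PP(a>s)^3=o(s^{-2+2/d})\qquad\text{and}\qquad\PP(a>s)^2=o(s^{-2+4/d}).
\]
Therefore $\PP(X\ne\Cbd)\le C\nu(\bar s)\to0$. By \eqref{E:Mp} and the Efron--Stein inequality,
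\[
\Var X=o\bigl(L^{d-1}\bar s^{\,2/d}+L^{d-2}\bar s^{\,4/d}\bigr)=o(L^d).
\]
Thus (1) holds with $m_L':=\E X$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABDH} S.~Andres, M.T.~Barlow, J.-D.~Deuschel and B.M.~Hambly, Invariance principle for the random conductance model, \emph{Probab. Theory Related Fields} 156 (2013).

\bibitem{AN} S.~Andres and S.~Neukamm, Berry--Esseen theorem and quantitative homogenization for the random conductance model with degenerate conductances, arXiv:1706.09493.

\bibitem{ArDa} S.~Armstrong and J.-P.~Daniel, Calder\'on--Zygmund estimates for stochastic homogenization, \emph{J. Funct. Anal.} 270 (2016).

\bibitem{AD} S.~Armstrong and P.~Dario, Elliptic regularity and quantitative homogenization on percolation clusters, \emph{Comm. Pure Appl. Math.} 71 (2018).

\bibitem{AK} S.~Armstrong and T.~Kuusi, Renormalization group and elliptic homogenization in high contrast, \emph{Invent. Math.} 242 (2025).

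\bibitem{AKM} S.~Armstrong, T.~Kuusi and J.-C.~Mourrat, \emph{Quantitative Stochastic Homogenization and Large-Scale Regularity}, Springer, 2019.

\bibitem{BFJR} P.~Bella, J.~Fischer, M.~Josien and C.~Raithel, Regularity theorems for random elliptic operators on domains, arXiv:2604.01209.

\bibitem{BP} M.~Biskup and T.M.~Prescott, Functional CLT for random walk among bounded random conductances, \emph{Electron. J. Probab.} 12 (2007).

\bibitem{BSW} M.~Biskup, M.~Salvi and T.~Wolff, A central limit theorem for the effective conductance: Linear boundary data and small ellipticity contrasts, \emph{Comm. Math. Phys.} 328 (2014); arXiv:1210.2371.

\bibitem{Chatterjee} S.~Chatterjee, A new method of normal approximation, \emph{Ann. Probab.} 36 (2008).

\bibitem{CGS} L.H.Y.~Chen, L.~Goldstein and Q.-M.~Shao, \emph{Normal Approximation by Stein's Method}, Springer, 2011.

\bibitem{Dario} P.~Dario, Optimal corrector estimates on percolation cluster, \emph{Ann. Appl. Probab.} 31 (2021).

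\bibitem{DGO} M.~Duerinckx, A.~Gloria and F.~Otto, The structure of fluctuations in stochastic homogenization, \emph{Comm. Math. Phys.} 377 (2020); arXiv:1602.01717.

\bibitem{DO} M.~Duerinckx and F.~Otto, Higher-order pathwise theory of fluctuations in stochastic homogenization, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 8 (2020).

\bibitem{GNO} A.~Gloria, S.~Neukamm and F.~Otto, A regularity theory for random elliptic operators, \emph{Milan J. Math.} 88 (2020).

\bibitem{GN} A.~Gloria and J.~Nolen, A quantitative central limit theorem for the effective conductance on the discrete torus, \emph{Comm. Pure Appl. Math.} 69 (2016); arXiv:1410.5734.

\bibitem{GO} A.~Gloria and F.~Otto, An optimal variance estimate in stochastic homogenization of discrete elliptic equations, \emph{Ann. Probab.} 39 (2011).

\bibitem{GQ} A.~Gloria and S.~Qi, Moment bounds on correctors for the degenerate random conductance model, arXiv:2605.20115.

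\bibitem{Grimmett} G.~Grimmett, \emph{Percolation}, 2nd ed., Springer, 1999.

\bibitem{JKO} V.V.~Jikov, S.M.~Kozlov and O.A.~Oleinik, \emph{Homogenization of Differential Operators and Integral Functionals}, Springer, 1994.

\bibitem{LRP} R.~Lachi\`eze-Rey and G.~Peccati, New Berry--Esseen bounds for functionals of binomial point processes, \emph{Ann. Appl. Probab.} 27 (2017).

\bibitem{LL} G.F.~Lawler and V.~Limic, \emph{Random Walk: A Modern Introduction}, Cambridge University Press, 2010.

\bibitem{LSS} T.M.~Liggett, R.H.~Schonmann and A.M.~Stacey, Domination by product measures, \emph{Ann. Probab.} 25 (1997).

\bibitem{Mathieu} P.~Mathieu, Quenched invariance principles for random walks with random conductances, \emph{J. Stat. Phys.} 130 (2008).

\bibitem{McLeish} D.L.~McLeish, Dependent central limit theorems and invariance principles, \emph{Ann. Probab.} 2 (1974).

\bibitem{NS} A.~Naddaf and T.~Spencer, Estimates on the variance of some homogenization problems, unpublished manuscript, 1998.

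\bibitem{Nolen} J.~Nolen, Normal approximation for a random elliptic equation, \emph{Probab. Theory Related Fields} 159 (2014).

\bibitem{PePi} M.D.~Penrose and A.~Pisztora, Large deviations for discrete and continuous percolation, \emph{Adv. in Appl. Probab.} 28 (1996).

\bibitem{Rossignol} R.~Rossignol, Noise-stability and central limit theorems for effective resistance of random electric networks, \emph{Ann. Probab.} 44 (2016).

\bibitem{SZ} Q.-M.~Shao and Z.-S.~Zhang, Berry--Esseen bounds of normal and nonnormal approximation for unbounded exchangeable pairs, \emph{Ann. Probab.} 47 (2019); and Berry--Esseen bounds for functionals of independent random variables, \emph{Stochastic Process. Appl.} (2025).

\bibitem{Varadhan} S.R.S.~Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions II, in \emph{Asymptotic Problems in Probability Theory}, Pitman Res. Notes Math. 283, 1993.

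\bibitem{Wehr} J.~Wehr, A lower bound on the variance of conductance in random resistor networks, \emph{J. Stat. Phys.} 86 (1997).

\end{thebibliography}

\end{document}
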